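\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\m}{\mathsf{m}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Scattering for defocusing gBO above scaling]{Scattering for the Defocusing generalized Benjamin-Ono Equation in $H^s(\R)$, $s>\frac12-\frac1k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every even $k\ge4$, we prove that the defocusing generalized Benjamin-Ono equation is globally well-posed and scatters in $H^s(\R)$ for all $s$ above the scaling exponent $\frac12-\frac1k$. Large data scattering was known for $s=\frac12$ and $k\ge6$, by work of Kim and Kwon. We turn their monotonicity formula into a global spacetime estimate, and combine it with long-time bilinear estimates in which the low frequencies enter only through their energy. For $k=4$ we also use Dodson's theorem on the mass-critical Schr\"odinger equation.
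\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns real-valued solutions of the \emph{defocusing generalized Benjamin-Ono equation}
\begin{equation}\tag{gBO}\label{gBO}
\partial_tu+\partial_x(Du+u^{k+1})=0,\qquad u(0)=u_0,\qquad (t,x)\in\R\times\R.
\end{equation}
Here $k\ge4$ is even and $D=|\partial_x|=\mathcal H\partial_x$, with $\mathcal H$ the Hilbert transform. The linear propagator is $V(t)=e^{-t\partial_xD}$. The scaling $u\mapsto\Theta^{-1/k}u(\Theta^{-2}t,\Theta^{-1}x)$ maps solutions to solutions and preserves the $\dot H^{s_k}$ norm, where
\[
s_k=\frac12-\frac1k.
\]
The \emph{mass} and the \emph{energy}
\[
M(u)=\int u^2\,dx,\qquad E(u)=\int\Big(\frac12uDu+\frac1{k+2}u^{k+2}\Big)dx
\]
are conserved, and together they control the $H^{\frac12}$ norm.

The local theory is available down to the scaling exponent. After work of Molinet and Ribaud \cite{MR} and of Burq and Planchon \cite{BP}, Vento \cite{V} treated large data in $H^s$ for all $s\ge s_k$. Kim and Kwon \cite{KK} obtained the subcritical form which we use. The spaces $\dot Y^\mu$ are defined in the Notations below.

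\begin{thm}[Local theory, \cite{V}, {\cite[Theorem 1.2, Proposition 3.9]{KK}}]\label{thm:local}
Let $s>s_k$. Each $u_0\in H^s$ generates a unique solution in $C_IH^s\cap L^k_xL^\infty_I\cap\dot Y^0_I\cap\dot Y^s_I$, where $I=[-T,T]$ and $T=T(\|u_0\|_{H^s})$. It depends continuously on $u_0$, and higher Sobolev regularity persists throughout its lifespan. If $s\ge\frac12$, the solution is global and conserves $M$ and $E$.
\end{thm}

A global solution \emph{scatters in $H^s$} if $V(-t)u(t)$ has limits in $H^s$ as $t\to\pm\infty$. Kim and Kwon \cite[Theorem 1.3]{KK} proved scattering in $H^{\frac12}$ for $k\ge6$. Their proof uses concentration compactness and a version of Tao's monotonicity formula \cite{T}, following Dodson's treatment \cite{DKdV} of the generalized KdV equation. They left the case $k=4$ open. Campos, Linares and Santos \cite{CLS} recently proved energy space scattering for the dispersion $D^\alpha\partial_x$ with $1<\alpha\le2$, a range which excludes \eqref{gBO}. We are not aware of a large data global result for \eqref{gBO} with $k\ge4$ below $H^{\frac12}$.

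Our main result covers all even $k\ge4$ and the whole subcritical range.

\begin{thm}[Global well-posedness and scattering]\label{thm:main}
Let $k\ge4$ be even and $s>s_k$. For every $u_0\in H^s$, the solution of \eqref{gBO} is global and scatters in $H^s$. Moreover,
\[
\|u\|_{L^\infty_tH^{s_k}}+\|u\|_{\dot Y^{s_k}_\R}+\|u\|_{L^k_xL^\infty_t}\le \mathcal L(\|u_0\|_{H^s})
\]
for a function $\mathcal L:[0,\infty)\to[0,\infty)$ depending only on $k$ and $s$. If $k\ge6$, then $\mathcal L$ can be taken to be a polynomial.
\end{thm}

\begin{rem}
The equation is scaling supercritical for $s<s_k$. We do not settle the endpoint $s=s_k$. Our argument needs the mass of a rescaled solution to be bounded by a power of the reciprocal of its truncated energy, and this is where $s>s_k$ is essential.
\end{rem}

\subsection*{Outline of the Proof and Ideas}

As in the $I$-method \cite{CKSTT}, we rescale so that the frequencies $\le1$ have energy $\epsilon^2$ and the higher frequencies have size $\epsilon$ in $H^s$. The mass is then at most $\epsilon^{-C_0}$, where $C_0\to\infty$ as $s\to s_k$. We must show that this situation persists for all time.

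All increments are bounded by a quantity $\omega_\lambda$, which measures the bilinear interactions of the frequencies $\ge\lambda$. A high frequency wave overtakes the low frequency energy only once. This yields the recursion
\[
\omega_\lambda\lesssim_\lambda\epsilon^4+\epsilon^\gamma\omega_{c\lambda},
\]
in which the mass does not appear. Iteration gains any power of $\epsilon$, so we only need a starting bound with polynomial loss. We obtain it from the monotonicity formula. In \cite{KK}, localizing that formula costs a small error per unit time. Here we take $|P_+u|^2$ as the mass density. The quartic terms then form an exact square, which absorbs the errors globally in time.

For $k\ge6$, the resulting bounds imply scattering by interpolation. For $k=4$ there is a further obstruction. The free evolution of $n^{-1/2}\varphi(x/n)\cos x$ tends to zero uniformly as $n\to\infty$, but not in $L^4_xL^\infty_t$. Such wave packets follow the quintic Schr\"odinger equation, as was observed for generalized KdV in \cite{T,KKSV}. We show that $D^{1/4}P_+u$ nearly solves that equation whenever the amplitude is small, and apply Dodson's theorem \cite{DNLS}.

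Several ingredients come from work on Schr\"odinger equations. The identity \eqref{eq:PV} is due to Planchon and Vega \cite{PV}. Its use with frequency localized densities and arbitrary translations follows Ifrim and Tataru \cite{IT}. Induction on the frequency threshold goes back to Dodson's long-time Strichartz estimates; see \cite{DNLS}. The closest results in method are those of Su and Zhao \cite{SZ}, who reach $s>\frac12$ for the cubic equation on $\R^3$ by the $I$-method and long-time bilinear estimates, and of \cite{R2} on $\R^2$, where low frequency energy is paired with high frequency momentum. We use no estimate from these two papers.

\subsection*{Notations}

Implicit constants may depend on $k$ and $s$. A \emph{smooth solution} is one with data in $H^\infty$; it is global by Theorem \ref{thm:local}. We write $\|\cdot\|_p$ for the $L^p$ norm in spacetime over the time interval under discussion, and $F^h=F(\cdot+h)$ for spatial translates. The projections to positive and negative frequencies are $P_\pm$.

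Fix a sufficiently small $\delta=\delta(k)\le10^{-3}k^{-2}$ and put $r=1+\delta$. Frequencies $N,L$ range over $r^{\mathbb Z}$, and other cutoffs are rounded down to this set. The symbol of $P_{\le N}$ is $\chi(\xi/N)$, where $0\le\chi\le1$ is smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-r,r]$. Set
\[
P_N=P_{\le N}-P_{\le N/r},\qquad u_N=P_Nu,\qquad v_N=P_+u_N,
\]
and define $u_{\le N}$, $v_{\le N}$ likewise. We put
\[
\|u\|_{\dot Y^\mu_I}^2=\sum_NN^{2\mu}\big(N\|u_N\|^2_{L^\infty_xL^2_I}+N^{-1/2}\|u_N\|^2_{L^4_xL^\infty_I}\big).
\]
This norm dominates the $\dot X^\mu_I$ norm of \cite{KK}.

We call $K*F$ an \emph{average} of $F$ if $\|K\|_{L^1}\lesssim1$. A bound for a product which is uniform under translations of a factor remains true when that factor is replaced by an average. We use this, with H\"older's inequality, without comment. Note that $D^\alpha P_+P_{\le1}$ has an integrable kernel for $\alpha>0$. If the frequency supports of $w_1,w_2$ are at distance $\gtrsim N$, then
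\begin{equation}\label{eq:sep}
\|w_1w_2\|_2=\|w_1\bar w_2\|_2\lesssim N^{-1}\|\partial_x(w_1\bar w_2)\|_2.
\end{equation}
We also use the telescoping identity
\begin{equation}\label{eq:tel}
u^{k+1}-u_{\le L}^{k+1}=\sum_{N>L}u_N\sum_{j=0}^ku_{\le N}^ju_{\le N/r}^{k-j}.
\end{equation}
Compare the last $k$ factors with $u_{\le N/4k}$. Up to a function with frequencies $|\xi|\ge N/2$, the $N$th summand is then a sum of $O(1)$ products
\begin{equation}\label{eq:twohigh}
u_Nu_{N'}u_{\le N_1}\cdots u_{\le N_{k-1}},\qquad \frac N{4k}<N'\le N,\quad N_i\le N.
\end{equation}

\subsection*{Organization of the Paper}

Section \ref{sec:mono} contains the spacetime form of the monotonicity formula. Section \ref{sec:crit} reduces scattering to a priori bounds. The bilinear recursion is proved in Section \ref{sec:bil}, and the argument is closed in Section \ref{sec:proof}.

\section{Monotonicity Formula}\label{sec:mono}

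\subsection{Local Conservation Laws}

Suppose that $w_t-iw_{xx}=F$. Let $\rho=|w|^2$, $J=J[w]=\Im(\bar ww_x)$ and $\Sigma=2|w_x|^2-\frac12\rho_{xx}$. Then
\begin{equation}\label{eq:dens}
\rho_t+2J_x=2\Re(\bar wF),\qquad J_t+\Sigma_x=\Im(\bar Fw_x+\bar wF_x).
\end{equation}
We call the right sides the \emph{sources}. At positive frequencies, $J=\Re(\bar wDw)$ and its source is $\Re(\overline{Dw}F+\bar wDF)$. For two functions $w_1,w_2$, integration by parts gives
\begin{equation}\label{eq:PV}
\frac d{dt}\iint_{x<y}\big(\rho_1(x)J_2(y)-J_1(x)\rho_2(y)\big)=2\|\partial_x(w_1\bar w_2)\|_{L^2_x}^2+\cdots.
\end{equation}
The omitted terms are the four integrals obtained by replacing one density by its source.

Fix an even function $\phi\sim(1+|x|)^{-5/4}$ with $\int\phi=1$ and Fourier support in $[-1,1]$. One can take the convolution of $(1+|x|)^{-5/4}$ with a nonnegative band-limited Schwartz function. Then $|\phi'|+|D\phi|\lesssim\phi$. Put
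\[
\phi_X=X^{-1}\phi(\cdot/X),\qquad \Phi_X(x)=\int_0^x\phi_X,\qquad \av F_X=\phi_X*F.
\]
For a given $R\ge1$ we abbreviate $\av F=\av F_R$. For $X\ge R$,
\begin{equation}\label{eq:weights}
\phi_X*\phi_R\lesssim\phi_X\lesssim(X/R)^{1/4}\phi_R.
\end{equation}

In the rest of this section, $U\in C^1_IH^\infty$ is real, has frequencies in $[-2,2]$, satisfies $\|U\|_\infty\lesssim1$, and solves
\begin{equation}\label{eq:forced}
U_t+\partial_x(DU+f)=g_x,\qquad f=U^{k+1}.
\end{equation}
Let $v=P_+U$ and $z=D^{1/2}v$, so that $v_t-iv_{xx}=P_+(g_x-f_x)$. The forcing $g$ enters through
\[
\cS_{\alpha,\beta}[a]=\Re\int a\,\overline{D^\alpha v}\,D^\beta P_+g_x\,dx,\qquad \cS_*[a]=\int afg_x\,dx.
\]

\begin{lem}[Localized mass and energy]\label{lem:local}
Let $a=\Phi_R(\cdot-y)$ and $\mathcal T=\partial_xD^{1/2}P_+$, and let $J,\Sigma$ be the densities of $v$. With all averages evaluated at $y$,
\begin{align}
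\frac d{dt}\int a|v|^2&=\av{2J+\tfrac{k+1}{k+2}U^{k+2}}+\cR_1+2\cS_{0,0},\label{eq:law1}\\
\frac d{dt}\int a\big(J+\tfrac{U^{k+2}}{k+2}\big)&=\av{\Sigma+\tfrac32fDU+\tfrac12f^2}+\cR_2+\cS_{1,0}+\cS_{0,1}+\cS_*,\label{eq:law2}\\
\frac d{dt}\int a\big(|z|^2+\tfrac{U^{k+2}}{k+2}\big)&=\av{2J[z]+\tfrac12f^2}-2\Re\int\bar z[a,\mathcal T]f+2\cS_{\frac12,\frac12}+\cS_*.\label{eq:law3}
\end{align}
Here
\begin{equation}\label{eq:rem}
|\cR_1|\lesssim\sum_{X=R,2R,4R,\dots}\big\langle|\tilde v_X|\av{|f|}_X\big\rangle_X,\qquad|\cR_2|\lesssim R^{-1}\av{|v|^6},
\end{equation}
where $\tilde v_X$ is a smooth truncation of $v$ to frequencies $\lesssim1/X$.
\end{lem}

\begin{proof}
Use \eqref{eq:dens} and $\partial_t\frac{U^{k+2}}{k+2}=f(g_x-\partial_xDU-f_x)$. Move $P_+$ onto the other factor, and substitute
\[
P_+(av)=av-P_-(av),\qquad DP_+(av)=aDv-ia'v+i\partial_xP_-(av),
\]
together with the first identity for $Dv$. Since $2\Re v=U$ and $2\Im v_x=DU$, integration by parts gives \eqref{eq:law1} and \eqref{eq:law2} with
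\begin{align*}
\cR_1&=2\Re\int\overline{P_-(av)}f_x,\\
\cR_2&=\int a''f\Im v+\Re\int\overline{\big(P_-(aDv)-i\partial_xP_-(av)\big)}f_x.
\end{align*}
For \eqref{eq:law3}, use $\partial_xDU=2\Re\mathcal Tz$ and $\mathcal T^*=-\mathcal T$.

Decompose $a=\sum_Xa_X$ dyadically, with $a_X$ at frequency $\sim1/X$. Since $a$ is odd about $y$, the sum converges pointwise and boundedly. Since $a'=\phi_R(\cdot-y)$, we have $|a_X|\lesssim X\phi_X(\cdot-y)$. The function $P_-(a_Xv)=P_-(a_X\tilde v_X)$ has frequencies $\lesssim1/X$. Truncated to these frequencies, $\partial_x^jP_-$ has kernel $O(X^{-j}\phi_X)$ for $j=1,2$. This gives the bound for $\cR_1$.

In $\cR_2$ there is one more derivative, and $|D\tilde v_X|\lesssim X^{-1}\av{|v|}_X$. As $|f|\lesssim|v|^5$, H\"older's inequality gives $|\cR_2|\lesssim\sum_XX^{-1}\av{|v|^6}_X$. We conclude by \eqref{eq:weights}.
\end{proof}

\subsection{A Global Spacetime Estimate}

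\begin{prop}[Interaction estimate]\label{prop:mor}
Suppose that $M(U(t))\le M$ on $I$, where $M\ge1$. Let $R=CM^5$ with $C=C(k)$ large. Then
\[
\sup_h\|\partial_x(v\overline{v^h})\|_2^2+\|v\|_8^8\lesssim M^{O(1)}(1+\mathrm{Err}),
\]
where, with the weight $a=\Phi_R(\cdot-y)$,
\[
\mathrm{Err}=\sup_h\int_I\!\int\av{|v|^2}(y+h)\big(|\cS_{0,0}|+|\cS_{1,0}|+|\cS_{0,1}|+|\cS_*|\big)\,dy\,dt.
\]
\end{prop}

\begin{proof}
We may assume $v(t)\ne0$ in the fixed time estimates. Write $\|F\|_y^2=\av{|F|^2}(y)$, and define the following functions of $y$:
\[
\m=\av{|v|^2},\qquad\dd=\av{|v|^6},\qquad\p=\av{U^{k+2}},\qquad\nu=\av J/\m.
\]
For fixed $y$, put $A=Dv-\nu(y)v$. Then $\Re\av{A\bar v}=0$ and $\|Dv\|_y^2=\nu^2\m+\|A\|_y^2$. Also $\|f\|_y^2\lesssim\dd$ and $\p\lesssim\min(\m,\dd)$.

Let $e=J+\frac{U^{k+2}}{k+2}$ and
\[
\cI_h(t)=\iint(\Phi_R*\phi_R)(x'-x-h)\,|v(x)|^2e(x')\,dx\,dx'.
\]
We have $|\cI_h|\lesssim M^2$. By Fubini's theorem,
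\begin{equation}\label{eq:Ih}
\cI_h'=\int\Big(\m(y)\cdot\eqref{eq:law2}(y+h)-\av e(y+h)\cdot\eqref{eq:law1}(y)\Big)dy.
\end{equation}
Since $v$ is band-limited, $|\av e|\lesssim\m$. Hence the $\cS$ terms contribute $O(\mathrm{Err})$ after integration in time, and we omit them below.

\emph{Step 1: the remainders.} Put $\theta=(M/R)^{1/2}$. By Cauchy-Schwarz,
\begin{equation}\label{eq:fX}
\av{|f|}_X^2\le\av{U^6}_X\av{U^{2k-4}}_X\lesssim MX^{-1}\av{|v|^6}_X.
\end{equation}
Let $\tilde A_X$ be the truncation of $A$. Then $\nu\tilde v_X=D\tilde v_X-\tilde A_X$. So \eqref{eq:rem}, \eqref{eq:fX} and \eqref{eq:weights} give
\begin{equation}\label{eq:R1}
|\cR_1|\lesssim\theta(\m\dd)^{1/2},\qquad|\nu\cR_1|+|\cR_2|\lesssim\theta(\|A\|_y^2+\dd).
\end{equation}
For $h=0$, the remainders therefore contribute $O(\theta\m(\|A\|_y^2+\dd))$ to the integrand of \eqref{eq:Ih}.

\emph{Step 2: positivity.} This is a localized form of the Gram matrix argument of \cite{T,KK}. Let $\tau=\frac{k+3}{k+2}\le\frac76$. Since $DU=\nu U+2\Re A$, the main part of the integrand for $h=0$ equals
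\[
-\tfrac12\m\m''+\m\Big(2\|A\|_y^2+2\tau\Re\av{f\bar A}+\tfrac12\|f\|_y^2+(\tfrac32-\tau)\av{fDU}\Big)-\tfrac{k+1}{(k+2)^2}\av{Uf}^2.
\]
The singular integral formula for $D$ and convexity give $fDU\ge\frac1{k+2}D(U^{k+2})$ pointwise \cite{CC}. Hence $\av{fDU}\ge-CR^{-1}\dd$.

Write $f=f_0+f_++\bar f_+$, where $f_0=P_{\le4/R}f$ and $f_+=P_+(f-f_0)$. By \eqref{eq:fX}, $\|f_0\|_y\lesssim\theta\dd^{1/2}$. So $f_0$ can be dropped from the other terms at the cost of an error as in Step 1. By frequency support, $\av{f_+A}=\av{f_+v}=\av{f_+^2}=0$. Write $f_+=\beta v+B$ with $\beta\in\R$ and $\Re\av{B\bar v}=0$. Apart from $-\frac12\m\m''$, what remains is
\[
\m\Big(2\|A\|_y^2+2\tau\Re\av{B\bar A}+\|B\|_y^2+\big(1-\tfrac{4(k+1)}{(k+2)^2}\big)\beta^2\m\Big)\ge(2-\tau^2)\m\|A\|_y^2.
\]
As $2-\tau^2>\frac12$ and $\theta$ is small, we obtain
\begin{equation}\label{eq:I0}
\cI_0'\ge\frac12\int\big(\m\|A\|_y^2+(\m')^2\big)dy-C\theta\int\m\dd\,dy.
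\end{equation}

\emph{Step 3: absorbing the error.} Let $\varrho=|v|$, $\psi=\phi_R*\phi_R$ and $n=\psi*\varrho^2$. Since $|\varrho_x|\le|A|$,
\[
\mathcal D:=\int n\varrho_x^2\,dx\le\int\m\|A\|_y^2\,dy.
\]
Cauchy-Schwarz gives $|n_x|\le2n^{1/2}(\psi*\varrho_x^2)^{1/2}$. Hence
\[
\|n^{1/2}\varrho^2\|_{L^\infty_x}\le\int\big(2n^{1/2}\varrho|\varrho_x|+(\psi*\varrho_x^2)^{1/2}\varrho^2\big)dx\le3(M\mathcal D)^{1/2}.
\]
Therefore $\int\m\dd\,dy=\int n\varrho^6dx\le9M^2\mathcal D$. By the choice of $R$, the last term of \eqref{eq:I0} is absorbed. Since $v$ is band-limited, $\varrho^2\lesssim Rn$. Integration in time now yields
\begin{equation}\label{eq:h0}
\|v\|_8^8+\int_I\!\int(\m')^2dy\,dt\lesssim M^{O(1)}(1+\mathrm{Err}).
\end{equation}

\emph{Step 4: translations.} A subscript $h$ now means evaluation at $y+h$. Put
\[
\mathsf q=\m(\|A\|^2)_h+\m_h\|A\|_y^2+\m\m_h(\nu-\nu_h)^2\ge0.
\]
Expanding the square gives
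\[
Q_h:=\int\psi(h'-h)\|\partial_x(v\overline{v^{h'}})\|_{L^2_x}^2dh'=\int\big(\mathsf q+\tfrac12\m'\m_h'\big)dy,
\]
and the quartic terms of $\cI_h'+\cI_{-h}'$ add up to $2Q_h$. Writing $\nu_h=\nu+(\nu_h-\nu)$, we get from \eqref{eq:R1}
\[
|\av e_h\cR_1|\lesssim\theta(\mathsf q+\m_h\dd+\m\dd_h).
\]
The term $\theta\mathsf q$ is absorbed. By H\"older's inequality, every other term of degree greater than four has $y$-integral $O(\|v\|_{L^8_x}^8)$. So \eqref{eq:h0} bounds $\int_IQ_h\,dt$ uniformly in $h$. Finally, $\partial_x(v\overline{v^h})$ is band-limited in $h$, whence $\|\partial_x(v\overline{v^h})\|_{L^2_x}^2\lesssim RQ_h$.
\end{proof}

\section{Scattering Criterion}\label{sec:crit}

We recall the linear estimates in \cite[Lemma 3.1]{KK}, which go back to \cite{KPV,BP}. Let each of $(\alpha,p,q)$ and $(\tilde\alpha,\tilde p,\tilde q)$ be $(\frac12,\infty,2)$, $(0,6,6)$, or $(\frac1p-\frac12,p,\infty)$ with $4\le p<\infty$. If $w_t+\partial_xDw=G$ on an interval containing $t_0$, then
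\begin{equation}\label{eq:lin}
\|w\|_{L^\infty_tL^2_x}+\|D^\alpha w\|_{L^p_xL^q_t}\lesssim\|w(t_0)\|_{L^2}+\|D^{-\tilde\alpha}G\|_{L^{\tilde p'}_xL^{\tilde q'}_t}.
\end{equation}
At positive frequencies this flow is the Schr\"odinger flow. Telescoping as in \eqref{eq:tel}, we also have
\begin{equation}\label{eq:nonlin}
\|P_N(f_0\cdots f_k)\|_{L^1_xL^2_t}\lesssim\sum_i\sum_{N_1\gtrsim N}\|P_{N_1}f_i\|_{L^\infty_xL^2_t}\prod_{j\ne i}\|f_j\|_{L^k_xL^\infty_t}.
\end{equation}

\begin{thm}[Dodson \cite{DNLS}]\label{thm:dodson}
Every solution of $iy_t+y_{xx}=10|y|^4y$ with $\|y(t_0)\|_{L^2}\le A$ is global and satisfies $\|y\|_{L^6(\R\times\R)}\le K_0(A)$.
\end{thm}

We use the following standard consequence. Suppose that $z\in L^6(I\times\R)$ satisfies the Duhamel formula of this equation, with data of norm at most $A$, up to an error whose $L^6$ norm is small in terms of $A$. Then $\|z\|_6\le K_0(A)+1$. To see this, split $I$ into $O_A(1)$ intervals on which the exact solution $y$ is small in $L^6$, and estimate $z-y$ on them successively by Strichartz's inequality and continuity.

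\begin{prop}[Scattering criterion]\label{prop:crit}
Let $s_k<s<\frac12$, $d_N=\min(N^{-1/8},N^{-s})$ and $A\ge2$. Suppose that a smooth solution satisfies, on a compact interval $I$,
\begin{equation}\label{eq:apriori}
\|u_N\|_{L^\infty_tL^2_x}+N^{1/2}\|u_N\|_{L^\infty_xL^2_t}\le Ad_N\quad\text{for all }N,\qquad\|u\|_8\le A.
\end{equation}
Then $\|u\|_{L^k_xL^\infty_I}\le C(A)$, independently of $I$. For $k\ge6$, $C(A)$ is a polynomial.
\end{prop}

\begin{proof}
For $I'\subset I$, let $Z(I')=\|u\|_{L^k_xL^\infty_{I'}}$. This depends continuously on the endpoints. It is $O(A)$ when $I'$ is a point, because $\sum N^{s_k}d_N<\infty$. To prove $Z(I')\le K$ for some $K\gg A$, we may therefore assume $Z(I')\le2K$. Constants $C_K$, $C_{K,N_0}$ below are polynomial in $A$ and the indicated parameters.

By \eqref{eq:apriori}, \eqref{eq:nonlin} and \eqref{eq:lin}, we have on $I'$
\begin{equation}\label{eq:pieces}
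N^{1/2}\|P_Nu^{k+1}\|_{L^1_xL^2_t}+\|D^\alpha u_N\|_{L^p_xL^q_t}\le C_Kd_N
\end{equation}
for the triples listed above. Let $\Pi=P_{\le N_0}-P_{\le1/N_0}$ and $\tilde u=\Pi u$. With $c_0=\min(\frac18,s-s_k)$,
\begin{equation}\label{eq:tail}
\|u-\tilde u\|_{L^k_xL^\infty_{I'}}\le C_KN_0^{-c_0}.
\end{equation}

\emph{Step 1: short intervals.} If $|I'|\le1$, the equation, Bernstein's inequality and \eqref{eq:pieces} give
\[
\int_{I'}\|\partial_t\tilde u\|_{L^k_x\cap L^\infty_x}dt\le C_{K,N_0}|I'|^{1/2}.
\]
Take $K=CA$, then $N_0$ large, then $T_0$ small. With \eqref{eq:tail}, we get $Z(I')\le CA$ whenever $|I'|\le T_0=A^{-O(1)}$.

It follows that, for any $N_0$, the function $\tilde u$ is H\"older continuous on $I\times\R$ with a constant polynomial in $A,N_0$. Divide $I$ into intervals of length about $T_0$. Each one on which $\|\tilde u\|_\infty>\eta$ carries an amount $(\eta/AN_0)^{O(1)}$ of the $L^8$ norm of $\tilde u$. Thus $I$ is a union of $(AN_0/\eta)^{O(1)}$ intervals $I'$, each of which has length at most $T_0$ or satisfies
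\begin{equation}\label{eq:small}
\|\tilde u\|_{L^\infty(I'\times\R)}\le\eta.
\end{equation}
It remains to bound $Z(I')$ under \eqref{eq:small}, for suitable $N_0$ and $\eta$.

\emph{Step 2: $k\ge6$.} Interpolation between $L^4_xL^\infty_t$ and $L^\infty_{t,x}$ gives
\[
Z(I')\le C_KN_0^{-c_0}+C_{K,N_0}\eta^{1-4/k}.
\]
Take $K=CA$, and then $N_0$ and $1/\eta$ equal to large powers of $A$.

\emph{Step 3: $k=4$.} Put $w=P_+\tilde u$, $z=D^{1/4}w$ and $\zeta=D^{1/4}P_+u$. Then
\[
i\zeta_t+\zeta_{xx}=10|z|^4z+e_1+e_2,
\]
where
\[
e_1=D^{5/4}P_+(u^5-\tilde u^5),\qquad e_2=D^{5/4}P_+\tilde u^5-10|z|^4z.
\]
Let $\mathcal G$ be the Schr\"odinger Duhamel operator from the left endpoint of $I'$, and set
\[
\|F\|_*=\|F\|_6+\|D^{-1/4}P_+\Pi F\|_{L^4_xL^\infty_t}.
\]
By \eqref{eq:lin}, \eqref{eq:nonlin}, \eqref{eq:pieces} and \eqref{eq:tail},
\begin{equation}\label{eq:e1}
\|\zeta-z\|_6+\|\mathcal Ge_1\|_*\le C_KN_0^{-c_0}.
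\end{equation}
We claim that, for $0<\theta\ll1/N_0$,
\begin{equation}\label{eq:e2}
\|\mathcal Ge_2\|_*\le C_{K,N_0}\theta+C(K,N_0,\theta)\eta^{3/4}.
\end{equation}

Assume this for the moment, and choose $N_0$, $\theta$, $\eta$ in this order, depending on $K$, so that \eqref{eq:e1} and \eqref{eq:e2} are small. Since $\|\zeta\|_{L^\infty_tL^2_x}\lesssim A$, Theorem \ref{thm:dodson} gives $\|z\|_6\le K_1(A)$. Then \eqref{eq:lin} and \eqref{eq:tail} give $Z(I')\lesssim A+K_1(A)^5+1$. This is at most $K$ if $K$ was chosen large in terms of $A$.

By duality, \eqref{eq:e2} reduces to a bound for $\iint\bar\psi e_2$. Here $\psi$ vanishes at the right endpoint of $I'$, and $i\psi_t+\psi_{xx}$ is either $P_{\le6N_0}G$ with $\|G\|_{6/5}\le1$, or $D^{-1/4}P_+\Pi G$ with $\|G\|_{L^{4/3}_xL^1_t}\le1$. We may take $G$ smooth. The Strichartz estimates and \eqref{eq:lin} bound $\psi$ in $L^\infty_tL^2_x\cap L^6_{t,x}$, and also in $L^4_xL^\infty_t$ in the second case.

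Use a smooth partition of unity to write $\psi=\sum\psi_j$ and $w=\sum w_j$, with the $j$th pieces at frequencies $|\xi-j\theta|\le\theta$. The sources \eqref{eq:dens} of all pieces are bounded in $L^1_{t,x}$. For $\psi_j$ this follows from the bounds just stated. For $w_j$ it follows from \eqref{eq:pieces}, by pairing $L^\infty_xL^2_t$ with $L^1_xL^2_t$. By \eqref{eq:PV} and \eqref{eq:sep}, any two pieces whose indices differ by at least $3$ have product bounded in $L^2_{t,x}$ by $C(K,N_0,\theta)$, uniformly under translations.

Expand $\iint\bar\psi e_2$ into products of six pieces. If two indices differ by at least $3$, put these two factors in $L^2$ and the other four in $L^8$. At least three of the four are pieces of $w$, and
\[
\|w_j\|_8\le\|w_j\|_6^{3/4}\|w_j\|_\infty^{1/4}\le C_{K,N_0}\eta^{1/4}.
\]
These products give the last term of \eqref{eq:e2}.

Otherwise all six frequencies are within $O(\theta)$ of some $\xi_0\gtrsim1/N_0$. In $\tilde u^5=(w+\bar w)^5$, only the term $10w^3\bar w^2$ then contributes. On each piece, replace $D^\alpha$ by $\xi_0^\alpha$, with relative error $C_{K,N_0}\theta$ in $L^6$. The leading terms cancel, since $(\xi_0^{1/4})^5=\xi_0^{5/4}$. The errors add up to at most $C_{K,N_0}\theta$, by H\"older's inequality and the bound $\sum_j\|F_j\|_6^6\lesssim\|F\|_6^6$. The latter follows by interpolation between $L^2$ and $L^\infty$. This proves \eqref{eq:e2}.
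\end{proof}

\section{Long-time Bilinear Estimates}\label{sec:bil}

\subsection{Bilinear Norms}

In this section we assume
\begin{equation}\label{eq:srange}
\frac1{k+2}<\sigma:=\frac12-s<\frac1k.
\end{equation}
Fix $C_0\ge1$. Let $0<\epsilon\le1$, and let $u$ be a smooth solution which satisfies, on a compact interval $I$,
\begin{equation}\label{eq:H}
M(u)\le\epsilon^{-C_0},\qquad E(u_{\le1}(t))\le4\epsilon^2,\qquad\|u_N(t)\|_{L^2}\le2\epsilon N^{-s}\quad(N\ge1).
\end{equation}
Put $\gamma=\frac2{k+2}$ and $\kappa=\epsilon^{2+C_0}$. For $L\le1$, define the nonnegative density
\[
e_L=|D^{1/2}v_{\le L}|^2+\frac1{k+2}u_{\le L}^{k+2}+\kappa|v_{\le L}|^2.
\]
By \eqref{eq:H} and Bernstein's inequality,
\begin{equation}\label{eq:basic}
\int e_L\,dx\lesssim\epsilon^2,\qquad\|u_{\le N}\|_\infty\lesssim\epsilon^\gamma\max(N,1)^\sigma,
\end{equation}
and $\|u_N\|_{L^\infty_tL^2_x}\lesssim_\lambda\epsilon N^{-s}$ for $N\ge\lambda$.

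Let $L_N$ be $\delta\min(N,1)$, rounded down. Define $X_N$ as the least constant such that, for all $h$,
\begin{align}
\|\partial_x(v_N\overline{v_{N'}^h})\|_2^2&\le X_NN^{1-2s}N'^{-2s}\qquad(L_N\le N'\le N),\label{eq:B1}\\
\big\||v_N|^2e_{L_N}^h\big\|_1&\le X_NN^{-1-2s}.\label{eq:B2}
\end{align}
Put $\omega_\lambda=\sup_{N\ge\lambda}X_N$. This is finite, because $u$ is smooth and $I$ is compact. Let $c=\delta^5$. The aim of this section is the following.

\begin{prop}[Frequency recursion]\label{prop:rec}
For $0<\lambda\le1$, we have
\[
\omega_\lambda\le C_\lambda(\epsilon^4+\epsilon^\gamma\omega_{c\lambda}),
\]
where $C_\lambda$ is independent of $I$ and $\epsilon$.
\end{prop}

We fix $\lambda$ and write $\omega=\omega_{c\lambda}$. Constants multiplying $\omega$ or a power of $\epsilon$ may depend on $\lambda$. We need the auxiliary quantities
\begin{align*}
b_N&=\sup_h\Big(\sup_{N'\le N/2}\|v_N\partial_xu^h_{\le N'}\|_2+\sup_{N/4\le N'\le N}\|\partial_x(v_N\overline{v^h_{N'}})\|_2\Big),\\
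\tilde b_N&=\sup_h\sup_{N'\le\delta^{-2}N}\|v_N(u^h_{\le N'})^{k-1}\|_2,\\
\Gamma_N&=\sum b_{N_1}\tilde b_{N_2}\quad\text{over }N_1,N_2\ge\delta N,\ \ \delta^2\le N_1/N_2\le\delta^{-2}.
\end{align*}
By \eqref{eq:sep} if $N'\ge N/4$, and by averaging otherwise,
\begin{equation}\label{eq:trans}
N'\|v_Nv^h_{N'}\|_2\lesssim b_N\qquad(N'\le r^{-3}N).
\end{equation}
Finally, let $\Lambda_NF=N(1+N|\cdot|)^{-10}*|F|$ and
\[
W_N=\sum_{|j|\le10k}v_{r^jN},\qquad F_N=(\Lambda_NW_N)^2(\Lambda_Nu_{\le2N})^k.
\]

\begin{lem}[Consequences of the bilinear bounds]\label{lem:cons}
For $N\ge2c\lambda$, uniformly in $h$,
\begin{align}
\|v_Nv^h_{N'}\|_2^2&\lesssim\omega N^{-1-2s}N'^{-2s}&&(\delta c\lambda\le N'\le r^{-3}N),\label{eq:a}\\
\big\||v_N|^2e^h_L\big\|_1&\lesssim\omega N^{-1-2s}&&(L\le\min(1,N/2)),\label{eq:b}\\
\|v_N\|_8^8&\lesssim\epsilon^4\omega N^{1-8s},\label{eq:d}\\
\|v_N(u^h_{\le N'})^m\|_2^2&\lesssim\omega N^{-2s+2m\sigma-2}&&(\tfrac k2+1\le m\le k,\ N'\le\delta^{-2}N),\label{eq:e}\\
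b_N&\lesssim\omega^{1/2}N^{1/2-2s}.\label{eq:c}
\end{align}
For $N,N'\ge\delta^3\lambda$,
\begin{equation}\label{eq:f}
\Gamma_N\lesssim\omega N^{-2s},\qquad\big\|F_N(\Lambda_{N'}W^h_{N'})^2\big\|_1\lesssim\epsilon^\gamma\omega(NN')^{-2s}.
\end{equation}
\end{lem}

\begin{proof}
If $N'\ge L_N$, then \eqref{eq:a} follows from \eqref{eq:B1} and \eqref{eq:sep}. If $N'<L_N$, then $v_{N'}$ is an average of $D^{1/2}v_{\le L_N}$, and we use \eqref{eq:B2}. For $L\le L_N$, \eqref{eq:b} follows from \eqref{eq:B2} by averaging. For larger $L$ we add $O(1)$ pieces covered by \eqref{eq:a}. Estimate \eqref{eq:d} follows from \eqref{eq:B1} and $\|\rho\|_{L^4}^4\lesssim\|\rho\|_{L^1}^2\|\rho_x\|_{L^2}^2$. It holds for all $N\ge c\lambda$.

For \eqref{eq:e} and \eqref{eq:c}, we may assume $N'\ge L_N$ and write $u_{\le N'}=u_{\le L_N}+\sum u_{N''}$. In \eqref{eq:e}, use the triangle inequality in $L^{2m}(|v_N|^2dx\,dt)$. The first term contributes $\omega N^{-1-2s}$ by \eqref{eq:B2}, which suffices because $2m\sigma>1$. For $N''\le r^{-3}N$, \eqref{eq:a} and Bernstein's inequality give
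\[
\|v_N(u^h_{N''})^m\|_2^2\lesssim\omega N^{-1-2s}N''^{\,2m\sigma-1},
\]
and these bounds sum geometrically. The remaining $O(1)$ pieces are estimated by \eqref{eq:d} and Bernstein's inequality, since $2m+2\ge8$. In \eqref{eq:c}, $\partial_xv_{\le L_N}$ is an average of $D^{1/2}v_{\le L_N}$. So we apply \eqref{eq:B2}, \eqref{eq:a} and \eqref{eq:B1}.

By \eqref{eq:c} and \eqref{eq:e}, each term of $\Gamma_N$ is $O(\omega N_1^{-2s+k\sigma-1})$. As $k\sigma<1$, this gives the first bound in \eqref{eq:f}. If $N$ and $N'$ differ by a factor of at least $4$, the second bound follows from \eqref{eq:a} and \eqref{eq:basic}. Otherwise we use H\"older's inequality in the form
\[
\iint|W|^4|\ell|^k\le\Big(\iint|W|^2|\ell|^{k+2}\Big)^{\frac k{k+2}}\Big(\iint|W|^{k+4}\Big)^{\frac2{k+2}},
\]
where $W$ and $\ell$ stand for translates of $W_N$ or $W_{N'}$, and of $u_{\le2N}$. By \eqref{eq:e}, the first integral on the right is $O(\omega N^{-4s+k\sigma-1})$. By \eqref{eq:d}, the second obeys the same bound with an extra factor $\epsilon^4$.
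\end{proof}

\subsection{Source Estimates}

The next lemma splits the source of a frequency localized density into a flux and an integrable error. Its constants are independent of $N$ and $\lambda$.

\begin{lem}[Sources at one frequency]\label{lem:source}
Let $P,Q$ be Fourier multipliers whose symbols are real, are supported in $[r^{-3}N,r^3N]$, and have $j$th derivatives $O_j(N^{-j})$. There is $G(t)\ge0$ with $\int_IG\lesssim\Gamma_N$ such that, for every real, bounded, Lipschitz function $a$,
\[
\Big|\Re\int a\,\overline{Pu}\,Q\partial_x(u^{k+1})\,dx\Big|\lesssim\|a\|_{L^\infty}G(t)+\int|a'|F_N\,dx.
\]
The same holds with $u$ replaced by $u_{\le L}$ on the left side, for $L\sim N$.
\end{lem}

\begin{proof}
First consider $u^{k+1}-u_{\le100kN}^{k+1}$. In \eqref{eq:tel}, only the products \eqref{eq:twohigh} survive the application of $Q$. Pair their first factor with $Pu$ by \eqref{eq:trans}, and put the other $k$ factors in $L^2$. The total is $O(\Gamma_N)$ in $L^1_{t,x}$.

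Next write $u_{\le100kN}=\ell+W+\bar W+\zeta$, where $\ell=u_{\le\delta N}$ and $W=W_N$. Then $\zeta$ is a sum of $O(1)$ pieces $u_{N'}$ with $N'>\delta N$ and $N'\notin[r^{-10k}N,r^{10k}N]$. By frequency support, $Q(\zeta\ell^k)=0$. Every other monomial containing $\zeta$ has a second factor from $\{\zeta,W,\bar W\}$. Pairing $\zeta$ with $Pu$ by \eqref{eq:trans}, we again get $O(\Gamma_N)$.

A monomial $W^j\bar W^{j'}\ell^{k+1-j-j'}$ has frequencies within $N/4$ of $(j-j')N$. Hence $Q(\ell+W+\bar W)^{k+1}=Q(\mathcal VW)$, with the \emph{real} potential
\[
\mathcal V=\sum_{j=0}^{k/2}c_j|W|^{2j}\ell^{k-2j}.
\]
With $\mathsf u=|W|+|\ell|$, we have $|\mathcal V_x|\lesssim|\partial_x|W|^2|\,\mathsf u^{k-2}+|\ell_x|\mathsf u^{k-1}$. Therefore
\begin{equation}\label{eq:Vx}
\begin{split}
\|W^hW^{h'}\mathcal V_x\|_1\lesssim{}&\|\partial_x|W|^2\|_2\|W^hW^{h'}\mathsf u^{k-2}\|_2\\
&+\|W^h\ell_x\|_2\|W^{h'}\mathsf u^{k-1}\|_2\lesssim\Gamma_N.
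\end{split}
\end{equation}
Note that $Pu=PW$. The kernel $K$ of $Q\partial_x$ satisfies $\int|hK(h)|dh\lesssim1$. So the commutator $[Q\partial_x,\mathcal V]W$ contributes an average of the products in \eqref{eq:Vx}.

We are left with $\int a\mathcal V\Re(\overline{PW}\,Q\partial_xW)$. Let $p,q$ be the symbols of $P,Q$. As a bilinear form in $(W,\bar W)$, the last factor has symbol
\[
\tfrac i2\big(p(\eta)\,\xi q(\xi)-p(\xi)\,\eta q(\eta)\big).
\]
This is $i(\xi-\eta)$ times a smooth symbol of order zero. Thus the factor equals $\partial_xB$, where $B$ is an average of the products $W^h\overline{W^{h'}}$ and $|B|\lesssim(\Lambda_NW)^2$. Integrate by parts. The term with $\mathcal V_x$ is covered by \eqref{eq:Vx}, and the term with $a'$ is bounded by $\int|a'|F_N$.

For the last assertion, $u_{\le L}$ is an average of $u$ with a Schwartz kernel at scale $1/N$. So all the bounds used above are inherited.
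\end{proof}

The function $U=u_{\le L}$ solves \eqref{eq:forced} with $g=U^{k+1}-P_{\le L}u^{k+1}$. We now estimate the terms $\cS$ for this forcing.

\begin{lem}[Sources at low frequency]\label{lem:low}
Let $\delta\lambda/2\le L\le1$ and $F^L=\sum_{\delta L<N\le2kL}F_N$. There is $G(t)\ge0$ with $\int_IG\lesssim\omega$ with the following property. Let $a$ be real, with $|a|\le1$ and Fourier support in $[-\delta^3L,\delta^3L]$. Then, for $\alpha,\beta\in\{0,\frac12,1\}$,
\[
|\cS_{\alpha,\beta}[a]|\lesssim_\lambda c_\alpha G+\int|a'|F^L\,dx,\qquad|\cS_*[a]|\lesssim_\lambda G,
\]
where $c_0=\kappa^{-1/2}$ and $c_{1/2}=c_1=1$.
\end{lem}

\begin{proof}
Write $g=g_0+\sum_{\delta L<N\le2kL}P_Ng$, where $g_0=P_{\le\delta L}(U^{k+1}-u^{k+1})$.

In $\cS_{\alpha,\beta}$, the piece $P_Ng$ is tested only against the frequencies of $v$ in $[r^{-2}N,r^2N]$, because $a$ is band-limited. We apply Lemma \ref{lem:source} to $U$ and to $u$, and use \eqref{eq:f}.

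By \eqref{eq:tel}, $g_0$ is an average of a sum of products \eqref{eq:twohigh} with $N>L$. So \eqref{eq:e} gives, for any function $\psi$,
\begin{equation}\label{eq:g0}
\sup_h\|\psi g_0^h\|_1\lesssim\omega^{1/2}\sum_{N>L}N^{-s}\sup_h\|u_N\psi^h\|_2.
\end{equation}
The operator $D^\beta P_+\partial_x$ acts on $g_0$ as an average. The result is tested only against $\psi=D^\alpha v_{\le2\delta L}$, and $\|u_N\psi^h\|_2\lesssim c_\alpha\omega^{1/2}$ by \eqref{eq:b}. This finishes the estimate of $\cS_{\alpha,\beta}$.

For the contribution of $g_0$ to $\cS_*$, use \eqref{eq:g0} with $\psi=U^{k+1}$, together with \eqref{eq:e}. The rest of $g$ is tested only against $(1-P_{\le\delta L/2})f$. Let $L'=\delta L/(8k)$. The function $u_{\le L'}^{k+1}$ contributes to neither factor. By \eqref{eq:tel} and \eqref{eq:e} with $m=k$,
\[
\|U^{k+1}-u_{\le L'}^{k+1}\|_2+\|u^{k+1}-u_{\le L'}^{k+1}\|_2\lesssim\omega^{1/2}.
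\]
We conclude by Cauchy-Schwarz.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rec}}

Fix $N\ge\lambda$. We have
\[
(\partial_t-i\partial_x^2)v_N=-P_+P_N\partial_x(u^{k+1}).
\]
So Lemma \ref{lem:source} applies to the source of $\rho[v_N]$ and, with an extra factor $N$, to that of $J[v_N]$.

For \eqref{eq:B1}, apply \eqref{eq:PV} to $v_N$ and $v^h_{N'}$. The functional is $O(\epsilon^4N(NN')^{-2s})$. In each source term, the weight $a$ is a primitive of a density of the other function. For example, if $a=\int_x^\infty J[v^h_{N'}]$, then
\[
\|a\|_{L^\infty}\lesssim\epsilon^2N'^{\,1-2s},\qquad|a'|\lesssim N'(\Lambda_{N'}W^h_{N'})^2.
\]
By Lemma \ref{lem:source} and \eqref{eq:f}, each of the four source terms has time integral $O(\epsilon^\gamma\omega N(NN')^{-2s})$. This is the required bound for \eqref{eq:B1}.

For \eqref{eq:B2}, let $w=v_N$, $L=L_N$, $e=e_L$ and $R=\delta^{-3}/L$. Put
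\[
\mathcal Y=\sup_h\big\||w|^2\av e^h\big\|_1,\qquad\cI(t)=\iint\Phi_R(x+h-x')|w(x)|^2e(x')\,dx\,dx'.
\]
Then $|\cI|\lesssim\epsilon^4N^{-2s}$. We differentiate $\cI$ and integrate over $I$. Call a term \emph{acceptable} if it is $O(\epsilon^\gamma\omega N^{-2s})$.

When the derivative falls on $|w|^2$, the main term is $2\iint\av e^hJ[w]$. We have
\begin{equation}\label{eq:gard}
J[w]=N|w|^2+\Re(\bar w\,K*w),\qquad\|K\|_{L^1}\le C\delta N,
\end{equation}
with an absolute constant $C$. So the main term is at least $2N\iint\av e^h|w|^2-C\delta N\mathcal Y$. By Lemma \ref{lem:source}, \eqref{eq:basic} and \eqref{eq:b}, the source of $|w|^2$ contributes
\[
O\big(\epsilon^2\Gamma_N+\epsilon^\gamma N^{k\sigma}\omega N^{-1-2s}\big),
\]
which is acceptable.

When the derivative falls on $e$, we obtain the right sides of \eqref{eq:law3} and of $\kappa$ times \eqref{eq:law1}, for $U=u_{\le L}$ and $y=x+h$, integrated against $-|w(x)|^2$. There are five kinds of terms.
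\begin{enumerate}
\item The linear fluxes $2J[z]$ and $2\kappa J[v]$ contribute at most $CL\mathcal Y\le C\delta N\mathcal Y$. Here $C$ is absolute, since $z$ and $v$ have frequencies at most $2L$.
\item The fluxes $f^2$ and $\kappa U^{k+2}$ are $O(\epsilon^\gamma e)$. They are acceptable by \eqref{eq:b}.
\item In the commutator we may replace $\mathcal T$ by $\mathcal TP_{\le4L}$, whose kernel $K$ satisfies $\int|hK(h)|dh\lesssim1$. By the fundamental theorem of calculus applied to the weight, the contribution is at most $C\sup_{h,h'}\||w|^2z^hf^{h'}\|_1$. This is acceptable, because $|z|\le e^{1/2}$ and $|f|\lesssim\epsilon^\gamma e^{1/2}$.
\item We have $\av{|f|}_X^2\le\av{U^2}_X\av{U^{2k}}_X\lesssim\epsilon^2X^{-1}\av{|v|^2}_X$. So \eqref{eq:rem} and \eqref{eq:weights} give $\kappa|\cR_1|\lesssim\epsilon\av e$, which is acceptable.
\item By Lemma \ref{lem:low}, the $\cS$ terms contribute
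\[
O\Big(\epsilon^2N^{-2s}\omega+\sup_h\big\||w^h|^2F^L\big\|_1\Big).
\]
This is acceptable by \eqref{eq:f}.
\end{enumerate}
Take the supremum over $h$. Since $\delta$ is small, the terms $C\delta N\mathcal Y$ are absorbed, and
\[
N\mathcal Y\lesssim(\epsilon^4+\epsilon^\gamma\omega)N^{-2s}.
\]
Finally, $z$, $U$ and $v$ have frequencies $\lesssim L\sim1/R$, so Jensen's inequality gives $e\lesssim\av e$ pointwise. This is the required bound for \eqref{eq:B2}. \qed

\section{Global Bounds and Scattering}\label{sec:proof}

\subsection{Closing the Bootstrap}

\begin{prop}[A priori bounds]\label{prop:apriori}
Assume \eqref{eq:srange} and fix $C_0\ge1$. There are $\epsilon_0,C>0$ with the following property. If $\epsilon\le\epsilon_0$ and a smooth solution satisfies
\begin{equation}\label{eq:data}
M(u)\le\epsilon^{-C_0},\qquad E(u_{\le1}(0))\le\epsilon^2,\qquad\|u_N(0)\|_{L^2}\le\epsilon N^{-s}\quad(N\ge1),
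\end{equation}
then \eqref{eq:apriori} holds with $A=\epsilon^{-C}$ on every compact interval.
\end{prop}

\begin{proof}
Suppose that \eqref{eq:H} holds on a compact interval $I\ni0$. Let $v=v_{\le1}$ and $\mathcal B=\sup_h\|\partial_x(v\overline{v^h})\|_2^2$.

\emph{Step 1: a starting bound.} Apply Proposition \ref{prop:mor} to $U=u_{\le1}$ with $M=\epsilon^{-C_0}$. By Lemma \ref{lem:low} with $\lambda=L=1$,
\[
\mathrm{Err}\lesssim M\kappa^{-1/2}\omega_c+\sup_h\big\||v^h|^2F^1\big\|_1.
\]
Split $v$ into $v_{\le\delta/8}$ and $O(1)$ pieces $v_{N'}$. By \eqref{eq:b} and \eqref{eq:f}, the last term is $O(\kappa^{-1}\omega_c)$. Hence
\begin{equation}\label{eq:start}
\mathcal B+\|v\|_8^8\lesssim\epsilon^{-C_1}(1+\omega_c),
\end{equation}
where $C_1$ depends only on $C_0$.

For $N\le\frac12$, both $v_N$ and $v_{\le N}$ are averages of $v$. Moreover, $e_{L_N}$ is bounded by an average of $|v_{\le L_N}|^2$. So \eqref{eq:sep} gives $X_N\lesssim_\lambda\mathcal B$ for $\lambda\le N\le\frac12$. Consequently,
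\[
\omega_\lambda\lesssim_\lambda\epsilon^{-C_1}(1+\omega_c)\qquad\text{for every }\lambda>0.
\]
The exponent $C_1$ does not depend on $\lambda$.

\emph{Step 2: iteration.} Fix $n$ with $n\gamma\ge C_1+4$. Applying Proposition \ref{prop:rec} $n$ times, we get
\[
\omega_c\lesssim_n\epsilon^4+\epsilon^{n\gamma}\omega_{c^{n+1}}\lesssim_n\epsilon^4(1+\omega_c).
\]
Thus $\omega_c\lesssim\epsilon^4$ for small $\epsilon$. Lemmas \ref{lem:source} and \ref{lem:low} with $a=1$ now give, for $t\in I$ and $N\ge1$,
\[
\|u_N(t)\|_{L^2}^2\le(\epsilon^2+C\epsilon^4)N^{-2s},\qquad E(u_{\le1}(t))\le\epsilon^2+C\epsilon^4.
\]
This improves \eqref{eq:H}. By continuity, \eqref{eq:H} and the bounds above hold on every compact interval.

The first term of \eqref{eq:apriori} is now controlled by \eqref{eq:H}. The $L^8$ bound follows from \eqref{eq:start} and \eqref{eq:d}, since $s>\frac18$.

\emph{Step 3: local smoothing.} Integrate the first identity of \eqref{eq:dens}, for $w=v_N$, against weights approximating the indicator function of a half-line. By \eqref{eq:gard} and Lemma \ref{lem:source},
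\begin{equation}\label{eq:kato}
N\|v_N\|_{L^\infty_xL^2_t}^2\lesssim\|v_N\|_{L^\infty_tL^2_x}^2+\Gamma_N+\|F_N\|_{L^\infty_xL^1_t},
\end{equation}
uniformly in $N$. Let $\mathcal K=\sup_NNd_N^{-2}\|v_N\|^2_{L^\infty_xL^2_t}$, which is finite.

For $N\ge\frac18$, \eqref{eq:f} and \eqref{eq:basic} bound the right side of \eqref{eq:kato} by $C(1+\epsilon^\gamma\mathcal K)d_N^2$.

For $N<\frac18$, the inequality $\|\rho\|_{L^\infty}^3\lesssim\|\rho\|_{L^1}\|\rho_x\|_{L^2}^2$ gives
\[
\|F_N\|_{L^\infty_xL^1_t}\lesssim\int_I\|v\|_{L^\infty_x}^6dt\lesssim M\mathcal B.
\]
In $\Gamma_N$, consider first the terms with $N_1,N_2\le\delta^2/2$. By averaging and \eqref{eq:sep}, they satisfy $b_{N_1}\lesssim\mathcal B^{1/2}$ and $\tilde b_{N_2}\lesssim\|v\|_8^4$. There are $O(\log(1/N))$ of them. The other terms add up to $O(\omega_c)$ by Lemma \ref{lem:cons}. Since $\log(1/N)\lesssim N^{-1/4}=d_N^2$, the right side of \eqref{eq:kato} is $O(\epsilon^{-C}d_N^2)$.

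Altogether, $\mathcal K\lesssim\epsilon^{-C}+\epsilon^\gamma\mathcal K$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Choose $s_0\le s$ satisfying \eqref{eq:srange}, and $s_1\in(s_k,s_0)$. We use the preceding results with the exponent $s_0$. Let $B=1+\|u_0\|_{H^s}$.

Suppose first that $u_0\in H^\infty$. Let $u^\Theta$ be the rescaled solution, where
\[
\Theta=\epsilon^{-2/(s_0-s_k)},\qquad\epsilon=c_1B^{-(k+2)/2},
\]
and $c_1>0$ is small. Then $\|u^\Theta(0)\|_{\dot H^{s_0}}\le\epsilon^2B$ and $M(u^\Theta)\le\Theta^{2s_k}B^2$. The inequality
\[
\|F\|_{L^{k+2}}^{k+2}\lesssim\|F\|_{\dot H^{1/2}}^2\|F\|_{\dot H^{s_k}}^k
\]
gives $E(u^\Theta_{\le1}(0))\lesssim\epsilon^4B^{k+2}$. So \eqref{eq:data} holds with $C_0=1+4s_k/(s_0-s_k)$.

Apply Propositions \ref{prop:apriori} and \ref{prop:crit}, then \eqref{eq:pieces} on the whole interval, and undo the scaling. We obtain
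\begin{equation}\label{eq:final}
\|u\|_{L^\infty_tH^{s_1}}+\|u\|_{\dot Y^{s_k}_\R}+\|u\|_{L^k_xL^\infty_t}\le\mathcal L(B),
\end{equation}
where $\mathcal L$ is a polynomial if $k\ge6$.

For general $u_0\in H^s$, approximate by $P_{\le N}u_0$. The local existence time in $H^{s_1}$ depends only on the norm. So \eqref{eq:final} and Theorem \ref{thm:local} show that $u$ is global, and that it is the limit of the approximations on compact time intervals. Hence $u$ obeys \eqref{eq:final}. By persistence of regularity, $u\in C_IH^s\cap\dot Y^0_I\cap\dot Y^s_I$ for every compact $I$.

It remains to prove scattering, say forward in time. For $\mu\ge0$, \eqref{eq:nonlin} gives
\begin{equation}\label{eq:N}
\mathcal N^\mu(I):=\Big(\sum_NN^{2\mu+1}\|P_Nu^{k+1}\|^2_{L^1_xL^2_I}\Big)^{1/2}\lesssim\|u\|^k_{L^k_xL^\infty_I}\|u\|_{\dot Y^\mu_I}.
\end{equation}
Thus $\mathcal N^{s_k}(\R)<\infty$, and $\mathcal N^{s_k}([T,\infty))\to0$ as $T\to\infty$ by dominated convergence. By \eqref{eq:lin}, $V(-t)u(t)$ converges to some $u_+$ in $\dot H^{s_k}$. The retarded estimate of \cite[Proposition 3.2]{KK} bounds $u-V(t)u_+$ in $L^k_xL^\infty_{[T,\infty)}$ by $C\mathcal N^{s_k}([T,\infty))$. The norm of $V(t)u_+$ in this space also tends to zero \cite[Lemma 4.1]{KK}. Hence $\|u\|_{L^k_xL^\infty_{[T,\infty)}}\to0$.

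Fix $T$ large. For $\mu\in\{0,s\}$ and every $T'>T$, \eqref{eq:lin} and \eqref{eq:N} give
\[
\|u\|_{\dot Y^\mu_{[T,T']}}\le C\|u(T)\|_{\dot H^\mu}+\tfrac12\|u\|_{\dot Y^\mu_{[T,T']}}.
\]
Therefore $\mathcal N^\mu([T,\infty))<\infty$ for both values of $\mu$. By dominated convergence and \eqref{eq:lin}, $V(-t)u(t)\to u_+$ in $H^s$. \qed

\end{document}
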